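\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\EE}{\operatorname{\mathbb{E}}}
\newcommand{\VV}{\operatorname{V}}
\newcommand{\DD}{\operatorname{D}}
\newcommand{\II}{\operatorname{I}}
\newcommand{\Ent}{\operatorname{S}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\half}{\tfrac12}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\proj}[1]{|#1\rangle\langle#1|}

\begin{document}

\title{A Polynomial Upper Bound on the Single-Copy Cost of Separable
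Measurements in Quantum State Testing and Estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a testing or estimation problem for $d$-dimensional quantum
states that is solved by a separable measurement on $n$ copies is also solved
by measuring $O(n^4\log^2 d)$ copies one at a time, adaptively and without
quantum memory. For estimation, a factor of four is lost in the accuracy.
Separable measurements include all LOCC protocols with any number of rounds.
Hence every exponential single-copy lower bound for such a problem extends to
all strategies that do not entangle the copies. Previously this had to be
proved for one family of problems at a time. We also show that the overhead
must grow with $d$, and that for search problems it can be exponential in the
number of qubits.
\end{abstract}

\noindent\textbf{Keywords:} quantum learning, sample complexity, LOCC,
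information theory.

\section{Introduction}

Quantum learning theory asks how many copies of an unknown state are needed to
answer a question about that state. This number depends strongly on the
measurements that the learner can perform. For several basic tasks a few
copies suffice if they can be measured jointly, whereas the number of copies
is exponential in the number of qubits if they are measured one at a
time~\cite{acq,cchl}.

Think of $n$ players who each hold one copy of a state $\rho$ on
$\mathbb{C}^d$. In a \emph{single-copy protocol} the players take one turn
each. A player chooses a measurement, possibly depending on the earlier
outcomes, announces the result and discards the copy. This model is also known
as learning without quantum memory. In an \emph{LOCC protocol} (local
operations and classical communication) the players keep their copies. They
may measure weakly, listen to the others, and return to their copies as often
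as they like. Every LOCC protocol implements a \emph{separable measurement},
that is, a measurement whose operators are sums of tensor products of positive
operators. There are separable measurements that LOCC protocols cannot
implement~\cite{bennett}. The survey~\cite{locc} describes these classes in
detail.

The exponential advantage of joint measurements is sometimes attributed to
quantum memory and sometimes to entanglement between the copies. These are
different resources, since an LOCC protocol has unlimited quantum memory but
creates no such entanglement. This raises the question whether a learner can
gain an exponential advantage without entangling the copies.

\subsection{Our Result}

We answer this question in the negative for all testing and estimation
problems.

\begin{definition}
A \emph{testing problem} consists of two disjoint sets of states on
$\mathbb{C}^d$. The learner has to decide which of them contains $\rho$.
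An \emph{estimation problem} is a map $\varphi$ from a set of states on
$\mathbb{C}^d$ to a metric space. To solve it with accuracy $\eta$, the learner
has to output a point within distance $\eta$ of $\varphi(\rho)$. In both cases
the answer must be correct with probability at least $2/3$ for every
admissible $\rho$.
\end{definition}

\begin{theorem}\label{thm:main-1}
Let $d\ge2$.
\begin{enumerate}
\item If a separable measurement on $n$ copies solves a testing problem, then
so does a single-copy protocol with $O(n^4\log^2 d)$ copies.
\item If a separable measurement on $n$ copies solves an estimation problem
with accuracy $\eta$, then a single-copy protocol with $O(n^4\log^2 d)$ copies
solves it with accuracy $4\eta$.
\end{enumerate}
The implied constants are absolute.
\end{theorem}

Thus a single-copy lower bound of $N$ for a testing problem implies a lower
bound of $\Omega(N^{1/4}/\sqrt{\log d})$ for LOCC protocols and separable
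measurements, no matter how it was proved. The theorem can also be applied to
the state $\rho^{\otimes c}$. It then says that measurements that are separable
across blocks of $c$ copies are polynomially equivalent to protocols that
measure $c$ copies at a time. In particular, exponential separations between
different values of $c$, such as those in~\cite{noller}, persist if all blocks
can be stored and revisited.

Theorem~\ref{thm:main-1} follows from a statement about the probabilities of
arbitrary events, which is given as Theorem~\ref{thm:main-2} in
Section~\ref{sec:main} once the notation is available. The next theorem shows
that the two models are really different. The dimension cannot be removed from
the bound, and the result fails for search problems, where many unrelated
answers may be correct.

\begin{theorem}\label{thm:limits}
Let $d=4^k$ with $k\ge2$.
\begin{enumerate}
\item There is a testing problem that is solved by a separable measurement on
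six copies, while single-copy protocols need $\Omega(\sqrt{\log d})$ copies.
\item There is a search problem that is solved by an LOCC protocol on two
copies, while single-copy protocols need $\Omega(d^{1/4})$ copies.
\end{enumerate}
\end{theorem}

Our results concern the number of copies only, and we make no claim about
running time. We do not determine the optimal exponents in
Theorem~\ref{thm:main-1}, nor whether it extends to the larger class of
measurements with positive partial transposes (PPT).

\subsection{Related Work}

Bubeck, Chen, and Li~\cite{bcl} proved that adaptive single-copy protocols are
suboptimal for mixedness testing. Aharonov, Cotler, and Qi~\cite{acq} and Chen,
Cotler, Huang, and Li~\cite{cchl} obtained exponential separations, and many
more have followed, for example~\cite{beckey,noller}. These results are stated
for protocols that finish with one copy, or one block of copies, before they
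touch the next. Harrow~\cite{harrow} proved lower bounds for purity and product
testing that hold for all PPT measurements and therefore for separable ones.
Hinsche and Helsen~\cite{hh} carried this method over to stabilizer testing.
Akresh and Beckey~\cite{ab} made it tight for purity and product testing, and
Akresh, Beckey, and Leditzky~\cite{abl} treated all unitarily invariant
properties. These bounds are sharper than those implied by
Theorem~\ref{thm:main-1}, but they rely on the symmetries of the problem at
hand. A polynomial relation between joint and single-copy measurements is known
for learning Boolean functions from quantum examples~\cite{ahs}. We know of no
earlier relation between single-copy protocols and LOCC or separable
measurements that holds for arbitrary problems. The analogous comparison of
sequential and full interaction has been studied in local differential
privacy~\cite{jmnr,jmr}.

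Our proof uses two kinds of known tools. The first comes from multi-party
communication complexity. Gronemeier~\cite{gronemeier} and
Jayram~\cite{jayram}, sharpening work of Bar-Yossef
\emph{et al.}~\cite{bjks}, showed that a protocol that notices a simultaneous
change of all inputs must be sensitive to the individual changes, with a loss
that is only linear in the number of players. Braverman
\emph{et al.}~\cite{bgmnw} applied this to distributed estimation.
Lemma~\ref{lem:product} is their inequality for separable measurements. Like
Gronemeier, we prove it by splitting a Kullback--Leibler distance over the
players while keeping the likelihood ratios away from zero.

The second tool comes from quantum de Finetti theorems. Brand\~ao and
Harrow~\cite{bh} and Li and Smith~\cite{ls} used the chain rule for mutual
information to prove such theorems for one-way LOCC measurements. Two recent
preprints~\cite{full-locc,unent} handle unrestricted LOCC, and the
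``forging lemma'' of~\cite{full-locc} also covers PPT measurements.
Lemma~\ref{lem:markov} is a statement of this kind, and we do not claim the
underlying fact as new. We prove it in full, by complex interpolation in the
manner of~\cite{wilde-rec,junge}, because we need the explicit form of the
approximation. A de Finetti theorem alone does not settle our question: a
mixture of states $\rho^{\otimes n}$ is separable to begin with, and the
measurement that Lemma~\ref{lem:markov} leads to acts jointly on many copies.
Our contribution is a protocol in which this measurement is never performed.
It occurs only in the analysis, where it certifies that a single-copy
measurement makes progress.

\section{Preliminaries}

\subsection{Notation}

All Hilbert spaces are finite-dimensional, $d\ge 2$, and logarithms are
natural. The identity operator is $\id$. We write $\|X\|$, $\|X\|_1$, and
$\|X\|_2$ for the operator norm, the trace norm, and the Hilbert--Schmidt norm,
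and $\langle X,Y\rangle=\tr X^*Y$. If $\xi$ is a state of a system $ABC$, then
$\xi_{AC}$, $\xi_C$, and so on are its marginals. An operator on a subsystem is
identified with its tensor product with the identity on the other subsystems.
For an operator $H$ on $AB$ we denote by $H^\Gamma$ its partial transpose
on~$B$.

\subsection{Information Theory}

For probability distributions $P$ and $Q$ on a finite set, $\VV(P,Q)$ is the
total variation distance and $\DD(P,Q)=\sum_tP(t)\log(P(t)/Q(t))$ is the
Kullback--Leibler distance. We use the standard inequalities
\begin{equation}\label{eq:distances}
 \VV(P,Q)^2\le\sum_t\Bigl(\sqrt{P(t)}-\sqrt{Q(t)}\Bigr)^2\le\DD(P,Q)\;.
\end{equation}
The von Neumann entropy is denoted by $\Ent$. The mutual information is
$\II(A:B)=\Ent(A)+\Ent(B)-\Ent(AB)$, and the conditional mutual information is
\[
 \II(A:B|C)=\Ent(AC)+\Ent(BC)-\Ent(C)-\Ent(ABC)\;.
\]
We need the bounds $0\le\Ent(A)\le\log\dim A$ and $\II(A:B)\le2\log\dim A$, the
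chain rule $\II(A:BC)=\II(A:C)+\II(A:B|C)$, and the data processing inequality,
by which a channel on $B$ cannot increase $\II(A:B)$. Proofs can be found
in~\cite{wilde-book}.

\subsection{Separable Measurements and Single-Copy Protocols}

A measurement $M$ is a finite family of positive semidefinite operators $M_t$
with sum $\id$. Its outcome distribution on a state $\rho$ is denoted by
$M(\rho)$, so that $M(\rho)(t)=\tr M_t\rho$.

\begin{definition}
A \emph{single-copy protocol} with $N$ copies measures at most $N$ copies of
$\rho$ in succession. Each measurement acts on one copy. The choice of this
measurement, and the final output, may depend on classical coin tosses and on
all earlier outcomes.
\end{definition}

\begin{definition}
A measurement $\Pi$ on $(\mathbb{C}^d)^{\otimes n}$ is \emph{separable} if each
of its operators is a sum of tensor products of $n$ positive semidefinite
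operators on $\mathbb{C}^d$. An \emph{event} is a set $T$ of outcomes, and its
operator is $\sum_{t\in T}\Pi_t$.
\end{definition}

Splitting an outcome into several outcomes does not change the operators of the
original events. We therefore always assume that
$\Pi_t=\Pi_{t,1}\otimes\dots\otimes\Pi_{t,n}$ with nonzero positive
semidefinite factors.

\section{The Single-Copy Cost of a Separable Measurement}\label{sec:main}

The following theorem is the main result of the paper.

\begin{theorem}\label{thm:main-2}
Let $\Pi$ be a separable measurement on $n$ copies of $\mathbb{C}^d$, let
$E_1,\dots,E_m$ be the operators of $m$ events of $\Pi$, and let $0<\eps<1$.
There is a single-copy protocol with
\[
 N=O\!\left(\frac{n^3\,(n\log d+\log m)\,\log d}{\eps^4}\right)
\]
copies that outputs numbers $x_1,\dots,x_m\in[0,1]$ such that, for every
state $\rho$,
\[
 \EE\max_{a}\bigl|x_a-\tr E_a\rho^{\otimes n}\bigr|\le\eps\;.
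\]
\end{theorem}

We first check that this implies the result announced in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main-1}]
We use $\eps=1/20$. By Markov's inequality, all estimates then have error less
than $1/6$ with probability at least $7/10$. For a testing problem we take the
single event that $\Pi$ accepts, and we accept if its estimate is at least
$1/2$.

For an estimation problem, let $\rho_1,\dots,\rho_m$ be admissible states whose
values $\varphi(\rho_a)$ have pairwise distances greater than $2\eta$. The
events that the output of $\Pi$ is within $\eta$ of $\varphi(\rho_a)$ are
disjoint. The operator of the $a$th such event has expectation at least $2/3$
in $\rho_a^{\otimes n}$, and so its trace is at least $2/3$. Hence
$m\le\frac32d^n$, and we may take the family to be maximal. Let $T_a$ be the
event that the output of $\Pi$ is within $3\eta$ of $\varphi(\rho_a)$. We apply
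Theorem~\ref{thm:main-2} to these events and output $\varphi(\rho_a)$ for an
index $a$ with the largest estimate.

By maximality, some $T_a$ has probability at least $2/3$ under
$\rho^{\otimes n}$. If all errors are less than $1/6$, the selected event thus
has probability greater than $1/3$. It therefore contains an outcome whose
output is within $\eta$ of $\varphi(\rho)$, and our answer is within $4\eta$ of
$\varphi(\rho)$. Since $\log m=O(n\log d)$, the number of copies is
$O(n^4\log^2d)$.
\end{proof}

Until the end of Section~\ref{sec:protocol}, the measurement $\Pi$ and the
operators $E_a$ are fixed.

\subsection{Some Basic Observations}

We use separability in two ways. The first is a bound on partial transposes.

\begin{observation}\label{obs:ppt}
The partial transpose of $E_a$ on any one copy lies between $0$ and $\id$.
\end{observation}

\begin{proof}
Both $E_a$ and $\id-E_a$ are sums of products of positive semidefinite
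operators, and transposing one factor preserves this form.
\end{proof}

The second is that $\Pi$ gives rise to measurements on a single copy. We feed
the real copy into position $j$ and a known state $\tau$ into all other
positions.

\begin{definition}
For a positive definite state $\tau$ and $j\in\{1,\dots,n\}$, let $M^{\tau,j}$
be the measurement on $\mathbb{C}^d$ with the operators
$M^{\tau,j}_t=\Pi_{t,j}\prod_{i\ne j}\tr(\Pi_{t,i}\tau)$.
\end{definition}

These operators sum to $\id$ because the $\Pi_t$ do. The next observation is
immediate from the product form of $\Pi_t$.

\begin{observation}\label{obs:product}
Let $P=\Pi(\tau^{\otimes n})$, let $\sigma_1,\dots,\sigma_n$ be states, and let
$r_j(t)=\tr(\Pi_{t,j}\sigma_j)/\tr(\Pi_{t,j}\tau)$. Then
\[
 M^{\tau,j}(\tau)=P,\qquad M^{\tau,j}(\sigma_j)=P\cdot r_j,\qquad
 \Pi(\sigma_1\otimes\dots\otimes\sigma_n)=P\cdot\prod_jr_j\;.
\]
\end{observation}

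This factorization yields the inequality of Gronemeier~\cite{gronemeier} and
Jayram~\cite{jayram} in the following form.

\begin{lemma}\label{lem:product}
For every positive definite state $\tau$ and all states
$\sigma_1,\dots,\sigma_n$,
\[
 \VV\bigl(\Pi(\sigma_1\otimes\dots\otimes\sigma_n),\Pi(\tau^{\otimes n})\bigr)^2
 \le8\sum_j\DD\bigl(M^{\tau,j}(\sigma_j),M^{\tau,j}(\tau)\bigr)\;.
\]
\end{lemma}

\begin{proof}
All expectations are over $t\sim P$. Put $R=\prod_jr_j$, $u_j=(1+r_j)/2$, and
$U=\prod_ju_j$. Observation~\ref{obs:product}, applied to the states $\sigma_j$
and to the states $(\sigma_j+\tau)/2$, shows that $R$, $u_j$, and $U$ have
mean~$1$. Let $h_j=(\sqrt{r_j}-1)^2$ and $h=\sum_j\EE h_j$.
By~\eqref{eq:distances} it suffices to prove $\EE(\sqrt R-1)^2\le8h$.

From $-\log u\le1/u-1$ and $\EE u_j=1$ we get
\[
 -\EE\log u_j\le\EE\frac{(u_j-1)^2}{u_j}
 =\EE\frac{(r_j-1)^2}{2(1+r_j)}\le\EE h_j\;.
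\]
Since $\sqrt U\ge1+\half\log U$, summing over $j$ gives
\[
 \EE(\sqrt U-1)^2=2-2\EE\sqrt U\le-\EE\log U\le h\;.
\]
Next, $\sqrt{r_j}=u_j\bigl(1-h_j/(1+r_j)\bigr)$ and
$0\le h_j/(1+r_j)\le\min\{1,h_j\}$. Therefore $\sqrt R\ge U(1-W)$, where
$W=\min\{1,\sum_jh_j\}$. Using $U\le2+2(\sqrt U-1)^2$ and $0\le W\le1$, we
obtain
\[
 1-\EE\sqrt R\le\EE UW\le2\EE W+2\EE(\sqrt U-1)^2\le4h\;.
\]
The claim follows because $\EE(\sqrt R-1)^2=2-2\EE\sqrt R$.
\end{proof}

\subsection{Main Idea of the Proof}

By a minimax argument we may assume that $\rho$ is drawn from a known prior.
The protocol keeps track of the posterior and of its mean $\bar\rho$, and its
estimates are the numbers $\tr E_a\bar\rho^{\otimes n}$. As long as these are
inaccurate, Lemma~\ref{lem:product} shows that one of the measurements
$M^{\bar\rho,j}$ reveals information about $\rho$. This does not yet bound the
number of steps by a power of $\log d$, because the entropy of the prior can be
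of order $d$ or larger. We therefore count only the information that an outcome
gives about $L$ further copies of $\rho$. The total amount of such information
is at most $L\log d$.

\begin{definition}
An \emph{ensemble} $p$ is a finite family of positive definite states
$\rho_\theta$ on $\mathbb{C}^d$ with probabilities $p_\theta>0$. We write
$\bar\rho=\sum_\theta p_\theta\rho_\theta$ and
$\omega_\ell(p)=\sum_\theta p_\theta\rho_\theta^{\otimes\ell}$, and we put
\[
 \err(p)=\sum_\theta p_\theta\max_a
 \bigl|\tr E_a(\rho_\theta^{\otimes n}-\bar\rho^{\otimes n})\bigr|\;.
\]
Draw $\theta$ from $p$, prepare $L+1$ copies of $\rho_\theta$, and apply a
measurement $M$ to one of them. Let $Y$ be the outcome and let $B_1,\dots,B_L$
be the remaining copies. The \emph{gain} of $M$ is
$\gamma_L(p,M)=\II(Y:B_1\dots B_L)$. Finally, let
$\gamma_L(p)=\max_j\gamma_L(p,M^{\bar\rho,j})$.
\end{definition}

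Let $p|y$ be the posterior given $Y=y$. It is again an ensemble, because the
states $\rho_\theta$ are positive definite. Since $Y$ is classical,
\begin{equation}\label{eq:gain}
 \gamma_L(p,M)=\Ent(\omega_L(p))-\EE_y\Ent(\omega_L(p|y))\;.
\end{equation}

We have to show that a large error forces a large gain. To do so we replace the
$n$ copies of $\rho_\theta$, one after the other, by other states. These are
posterior means given the outcome of a joint measurement on fewer than $L$
copies. The replacement hardly changes the statistics of $\Pi$. Moreover, any
measurement that tells the new states from $\bar\rho$ has a large gain.
Lemma~\ref{lem:product} is then applied to the new states.

\subsection{Replacing One Copy}

We begin with two auxiliary facts. Let
$\Sigma=\{z\in\mathbb{C}:0\le\re z\le\half\}$. All integrals with respect to
$s$ are over the real line.

\begin{lemma}\label{lem:strip}
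Let $G$ be holomorphic on a neighborhood of $\Sigma$ and bounded on $\Sigma$,
and let $G(0)$ be real. Then
\[
 G(0)=\int\frac{\re G(\half+is)}{\cosh\pi s}\,ds
      -\int\frac{\im G(is)}{\sinh\pi s}\,ds\;.
\]
\end{lemma}

\begin{proof}
Integrate $G(z)/\sin\pi z$ counterclockwise around $\Sigma$, with a small
half-disc around $0$ removed. The contributions of horizontal segments vanish
at infinity, and the half-circle contributes $-iG(0)$ in the limit. Since
$\sin\pi(\half+is)=\cosh\pi s$ and $\sin\pi is=i\sinh\pi s$, Cauchy's theorem
gives
\[
 i\int\frac{G(\half+is)}{\cosh\pi s}\,ds
 -\mathrm{p.v.}\!\int\frac{G(is)}{\sinh\pi s}\,ds-iG(0)=0\;.
\]
Now take imaginary parts. No principal value is needed for these, because
$\im G(0)=0$.
\end{proof}

\begin{lemma}\label{lem:transpose}
Let $X$, $H$, and $Y$ be operators on $BC$, $AB$, and $AC$, respectively. Then
$\|XHY\|_2\le\|H^\Gamma\|\cdot\|XY\|_2$, where both products are taken on
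$ABC$.
\end{lemma}

\begin{proof}
Write $H=\sum h_{ik,jl}\ket i\bra j_A\otimes\ket k\bra l_B$. Let
$R_{jk}=X\ket k_B\bra j_AY$, which is an operator from $AC$ to $BC$. The blocks
of $XHY$ are
\[
 \bra i_A\,XHY\,\ket l_B=\sum_{j,k}h_{ik,jl}R_{jk}\;.
\]
With $(i,l)$ as the row index and $(j,k)$ as the column index, the coefficients
form the matrix $H^\Gamma$. Hence
$\|XHY\|_2^2\le\|H^\Gamma\|^2\sum_{j,k}\|R_{jk}\|_2^2$. The case $H=\id$ of the
displayed formula shows that the $R_{jk}$ are the blocks of $XY$, so the last
sum equals $\|XY\|_2^2$.
\end{proof}

\begin{definition}
Let $g(z)=1/(1-z^2)$ and $w(s)=\re g(\half+is)/\cosh\pi s$.
\end{definition}

We have $g(is)=1/(1+s^2)$ and $g(\half+is)=1/(\frac34+s^2-is)$. Thus $w$ is
positive, and Lemma~\ref{lem:strip} for $G=g$ shows that $w$ is a probability
density. We also note that
\begin{equation}\label{eq:g}
 \int|g(\half+is)|^2ds+\int g(is)^2ds=\frac{2\pi}3+\frac\pi2=\frac{7\pi}6\;.
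\end{equation}

The next lemma recovers the expectation of $H$ from the marginals on $AC$ and
$BC$. As explained in the introduction, it is of the same type as the forging
lemma of~\cite{full-locc}.

\begin{lemma}\label{lem:markov}
Let $\xi$ be a positive definite state on $ABC$, and let $H$ be a Hermitian
operator on $AB$ with $\|H\|\le1$ and $\|H^\Gamma\|\le1$. For real $s$ let
\[
 c(s)=\tr\bigl(\xi_{AC}\,\xi_C^{-1/2+is}\,\xi_{BC}\,\xi_C^{-1/2-is}\,H\bigr)\;.
\]
Then $c(s)$ is real and
\[
 \Bigl|\tr\xi H-\int w(s)c(s)\,ds\Bigr|\le\sqrt{\tfrac73\,\II(A:B|C)}\;.
\]
\end{lemma}

\begin{proof}
If $H$ is a tensor product of two Hermitian operators, then tracing out $A$ and
$B$ turns $c(s)$ into the trace of a product of two Hermitian operators on $C$.
So $c(s)$ is real, and the general case follows by linearity. Define
\[
 Z_H(z)=\xi_{BC}^{z}\,\xi_C^{-z}\,H\,\xi_{AC}^{z},\qquad
 F(z)=\tr\xi^{1-z}Z_H(z),\qquad Q(z)=\tr\xi^{1-z}Z_\id(z)\;.
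\]
Both $F$ and $Q$ are finite linear combinations of functions $e^{\lambda z}$
with real $\lambda$. Hence they are entire and bounded on $\Sigma$. We have
$F(0)=\tr\xi H$, $Q(0)=1$, and
\[
 Q'(0)=\tr\xi\,(-\log\xi+\log\xi_{BC}-\log\xi_C+\log\xi_{AC})=-\II(A:B|C)\;.
\]

First consider $z=is$. The operators $X=\xi_C^{is}\xi_{BC}^{-is}\xi^{1/2+is}$
and $Y=\xi_{AC}^{is}\xi^{1/2}$ have Hilbert--Schmidt norm $1$, and
$F(is)=\langle X,HY\rangle$ and $Q(is)=\langle X,Y\rangle$. Let
$\delta_0(s)=\|X-Y\|_2$. As $\langle Y,HY\rangle$ is real and $\|H\|\le1$,
\begin{equation}\label{eq:left}
 \delta_0(s)^2=2-2\re Q(is),\qquad|\im F(is)|\le\delta_0(s)\;.
\end{equation}

Now consider $z=\half+is$. Here $\|\xi^z\|_2=1$ and
$F(z)=\langle\xi^z,Z_H(z)\rangle$, and likewise
$Q(z)=\langle\xi^z,Z_\id(z)\rangle$. By cyclicity of the trace,
$\langle Z_\id(z),Z_H(z)\rangle=c(s)$. Taking $H=\id$ in this identity and
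tracing out $A$ and $B$ gives
\[
 \|Z_\id(z)\|_2^2=\tr\bigl(\xi_C\,\xi_C^{-1/2+is}\,\xi_C\,\xi_C^{-1/2-is}\bigr)=1\;.
\]
Lemma~\ref{lem:transpose} then yields $\|Z_H(z)\|_2\le1$. With
$\delta_1(s)=\|\xi^z-Z_\id(z)\|_2$ we conclude that
\begin{equation}\label{eq:right}
 \delta_1(s)^2=2-2\re Q(\half+is),\qquad|F(\half+is)-c(s)|\le\delta_1(s)\;.
\end{equation}

We apply Lemma~\ref{lem:strip} twice. The function $(1-Q(z))/\sin\pi z$ has a
removable singularity at $0$ with value $\II(A:B|C)/\pi$. For this function the
lemma states that
\begin{equation}\label{eq:cmi}
 \int\frac{\delta_1(s)^2}{\cosh^2\pi s}\,ds
 +\int\frac{\delta_0(s)^2}{\sinh^2\pi s}\,ds=\frac2\pi\II(A:B|C)\;.
\end{equation}
For the function $gF$ it gives, since $c(s)$ and $g(is)$ are real,
\[
 \tr\xi H-\int w(s)c(s)\,ds
 =\int\frac{\re\bigl[g(\half+is)\,(F(\half+is)-c(s))\bigr]}{\cosh\pi s}\,ds
 -\int\frac{g(is)\im F(is)}{\sinh\pi s}\,ds\;.
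\]
By \eqref{eq:left} and \eqref{eq:right}, the absolute value of the right-hand
side is at most
\[
 \int|g(\half+is)|\,\frac{\delta_1(s)}{\cosh\pi s}\,ds
 +\int g(is)\,\frac{\delta_0(s)}{|\sinh\pi s|}\,ds\;.
\]
The Cauchy--Schwarz inequality, \eqref{eq:g}, and \eqref{eq:cmi} bound the
square of this expression by $\frac{7\pi}6\cdot\frac2\pi\II(A:B|C)$.
\end{proof}

We now let $C$ consist of further copies of the unknown state. The quantity
$c(s)$ then describes a rotated pretty good measurement~\cite{hw} on these
copies. It matters for us that the index $\theta$ of the true state can be
viewed as the \emph{outcome} of such a measurement. This is the source of the
second assertion below.

\begin{lemma}\label{lem:replace}
Let $p$ be an ensemble on $B=\mathbb{C}^d$, let $\alpha_\theta$ be states on a
system $A$, and let $L\ge1$. Let $H$ be a Hermitian operator on $AB$ with
$\|H\|\le1$ and $\|H^\Gamma\|\le1$. Then there are states $\sigma_\theta$ on
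$B$ such that
\begin{equation}\label{eq:replace-1}
 \Bigl|\sum_\theta p_\theta\tr H\bigl(\alpha_\theta\otimes(\rho_\theta-\sigma_\theta)\bigr)\Bigr|
 \le3\sqrt{\frac{\log\dim A}L}
\end{equation}
and, for every measurement $M$ on $B$,
\begin{equation}\label{eq:replace-2}
 \sum_\theta p_\theta\DD\bigl(M(\sigma_\theta),M(\bar\rho)\bigr)\le\gamma_L(p,M)\;.
\end{equation}
\end{lemma}

\begin{proof}
In the state $\sum_\theta p_\theta\alpha_\theta\otimes\rho_\theta^{\otimes L}$
on $AB_1\dots B_L$, the chain rule gives
\[
 \sum_{\ell=0}^{L-1}\II(A:B_{\ell+1}|B_1\dots B_\ell)
 =\II(A:B_1\dots B_L)\le2\log\dim A\;.
\]
So we can fix $\ell<L$ such that the state
$\xi=\sum_\theta p_\theta\,\alpha_\theta\otimes\rho_\theta\otimes\rho_\theta^{\otimes\ell}$
on $ABC$ satisfies $\II(A:B|C)\le(2/L)\log\dim A$. Its marginal on $C$ is
$\omega=\omega_\ell(p)$, which is positive definite. Put
\[
 K_\theta=p_\theta\int w(s)\,\omega^{-1/2-is}\rho_\theta^{\otimes\ell}\,\omega^{-1/2+is}\,ds,
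 \qquad
 \sigma_\theta=\frac1{p_\theta}\sum_{\theta'}p_{\theta'}
 \tr\bigl(K_\theta\rho_{\theta'}^{\otimes\ell}\bigr)\,\rho_{\theta'}\;.
\]
The operators $K_\theta$ are positive semidefinite and sum to $\id$, so they
form a measurement $K$ on $C$. Moreover $\tr K_\theta\omega=p_\theta$, so each
$\sigma_\theta$ is a state.

Substituting
$\xi_{AC}=\sum_\theta p_\theta\alpha_\theta\otimes\rho_\theta^{\otimes\ell}$
and
$\xi_{BC}=\sum_{\theta'}p_{\theta'}\rho_{\theta'}\otimes\rho_{\theta'}^{\otimes\ell}$
into the definition of $c(s)$, we get
\[
 \int w(s)c(s)\,ds
 =\sum_{\theta,\theta'}p_{\theta'}\tr\bigl(K_\theta\rho_{\theta'}^{\otimes\ell}\bigr)
  \tr H(\alpha_\theta\otimes\rho_{\theta'})
 =\sum_\theta p_\theta\tr H(\alpha_\theta\otimes\sigma_\theta)\;.
\]
If the $\alpha_\theta$ are positive definite, then so is $\xi$, and
Lemma~\ref{lem:markov} bounds the left-hand side of \eqref{eq:replace-1} by
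$(\frac73\II(A:B|C))^{1/2}$. For fixed $\ell$ the states $\sigma_\theta$ do not
depend on the $\alpha_\theta$, so this bound extends to arbitrary
$\alpha_\theta$ by continuity. As $14/3<9$, this proves~\eqref{eq:replace-1}.

For \eqref{eq:replace-2}, draw $\theta'$ from $p$ and prepare $L+1$ copies of
$\rho_{\theta'}$. Apply $M$ to one copy and $K$ to $\ell$ of the others, and
call the outcomes $Y$ and $\Phi$. Then
$\Pr\{\Phi=\theta,Y=y\}=p_\theta\tr M_y\sigma_\theta$, and $Y$ has the
distribution $M(\bar\rho)$. Hence the left-hand side of \eqref{eq:replace-2}
equals $\II(Y:\Phi)$. By the data processing inequality it is at most
$\gamma_L(p,M)$.
\end{proof}

\subsection{The Protocol}\label{sec:protocol}

We can now bound the error of an ensemble in terms of its gain. Let
$\Lambda=\log(2md^n)$.

\begin{lemma}\label{lem:progress}
For every ensemble $p$ and every $L\ge1$,
\[
 \err(p)\le3n\sqrt{\Lambda/L}+\sqrt{8n\,\gamma_L(p)}\;.
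\]
\end{lemma}

\begin{proof}
For each $\theta$ choose an index $a_\theta$ and a sign $\kappa_\theta$ such
that
$\kappa_\theta\tr E_{a_\theta}(\rho_\theta^{\otimes n}-\bar\rho^{\otimes n})$
is the maximum in the definition of $\err(p)$. Add a register of dimension $2m$
to the $n$ copies, and put
\[
 \beta_\theta=\proj{a_\theta,\kappa_\theta},\qquad
 H=\sum_{a}\sum_{\kappa=\pm1}\kappa\,\proj{a,\kappa}\otimes E_a\;.
\]
Then
$\err(p)=\sum_\theta p_\theta\tr H(\beta_\theta\otimes(\rho_\theta^{\otimes n}-\bar\rho^{\otimes n}))$.
By Observation~\ref{obs:ppt}, the operator $H$ and its partial transpose on any
one copy have norm at most $1$.

For $j=1,\dots,n$ in turn, we apply Lemma~\ref{lem:replace} with the $j$th copy
as $B$. The system $A$ consists of the register and the other $n-1$ copies, so
$\log\dim A\le\Lambda$. Its states are
\[
 \alpha_\theta=\beta_\theta\otimes\sigma^1_\theta\otimes\dots\otimes\sigma^{j-1}_\theta
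 \otimes\rho_\theta^{\otimes(n-j)}\;,
\]
where $\sigma^i_\theta$ are the states obtained in step $i$. Adding up the $n$
inequalities \eqref{eq:replace-1}, we find
\[
 \err(p)\le3n\sqrt{\Lambda/L}
 +\sum_\theta p_\theta\VV\bigl(\Pi(\sigma^1_\theta\otimes\dots\otimes\sigma^n_\theta),
 \Pi(\bar\rho^{\otimes n})\bigr)\;.
\]
By Jensen's inequality, Lemma~\ref{lem:product} with $\tau=\bar\rho$, and
\eqref{eq:replace-2}, the square of the last sum is at most
\[
 8\sum_j\sum_\theta p_\theta
 \DD\bigl(M^{\bar\rho,j}(\sigma^j_\theta),M^{\bar\rho,j}(\bar\rho)\bigr)
 \le8\sum_j\gamma_L(p,M^{\bar\rho,j})\le8n\,\gamma_L(p)\;.\qedhere
\]
\end{proof}

It remains to add up the gains and to remove the prior.

\begin{proof}[Proof of Theorem~\ref{thm:main-2}]
Let
\[
 L=\bigl\lceil(24n/\eps)^2\Lambda\bigr\rceil,\qquad
 N=\bigl\lceil512\,nL(\log d)/\eps^2\bigr\rceil\;.
\]
Then $N\ge n$, and $N$ has the claimed order. We call
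$\EE\max_a|x_a-\tr E_a\rho^{\otimes n}|$ the risk of a protocol at $\rho$.

First suppose that $\rho$ is drawn from an ensemble $p^{(0)}$. Let $p^{(k)}$ be
the posterior after $k$ measurements, and let $\bar\rho_k$ be its mean. The
protocol measures the next copy with one of the measurements
$M^{\bar\rho_k,j}$ whose gain is $\gamma_L(p^{(k)})$. By~\eqref{eq:gain},
\[
 \sum_{k=0}^{N-1}\EE\gamma_L(p^{(k)})
 =\Ent(\omega_L(p^{(0)}))-\EE\Ent(\omega_L(p^{(N)}))\le L\log d\;.
\]
Hence there is a fixed $k<N$ with $\EE\gamma_L(p^{(k)})\le(L\log d)/N$. The
protocol stops after $k$ measurements and outputs
$x_a=\tr E_a\bar\rho_k^{\otimes n}$. By Lemma~\ref{lem:progress} and Jensen's
inequality, its average risk is
\begin{equation}\label{eq:bayes}
 \EE\err(p^{(k)})\le3n\sqrt{\Lambda/L}+\sqrt{8nL(\log d)/N}\le\eps/4\;.
\end{equation}
Note that $N$ does not depend on the ensemble.

Now fix a finite family of positive definite states $\rho_\theta$ such that
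every state $\rho$ satisfies $\|\rho-\rho_\theta\|_1\le\eps/(4N)$ for some
$\theta$. Each single-copy protocol with $N$ copies has a vector of risks at
the states $\rho_\theta$, with entries in $[0,1]$. These vectors form a convex
set, since a protocol may toss coins. Suppose that none of them has all its
entries below $\eps/2$. Then the separating hyperplane theorem gives a
probability vector $p$ under which every protocol has average risk at least
$\eps/2$. After a small perturbation that makes all $p_\theta$ positive, this
contradicts~\eqref{eq:bayes}.

So some protocol has risk below $\eps/2$ at every $\rho_\theta$. Passing from
$\rho_\theta$ to a state $\rho$ with $\|\rho-\rho_\theta\|_1\le\eps/(4N)$
changes the distribution of the output by at most $\eps/4$ in total variation.
It changes each of the numbers $\tr E_a\rho^{\otimes n}$ by at most $\eps/4$.
Therefore the risk is at most $\eps$ at every state.
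\end{proof}

\section{Two Lower Bounds for Single-Copy Protocols}

In this section we prove Theorem~\ref{thm:limits}. Both lower bounds are proved
for a random input, so we may fix the coin tosses of the protocol. By refining
the measurements we may also assume that their operators have rank one. An
outcome is then described by a unit vector.

\subsection{A Testing Problem}

Let $\mathbb{F}$ be the field with four elements, let
$\Tr\colon\mathbb{F}\to\mathbb{F}_2$ be the trace, and index a basis of
$\mathbb{C}^d$ by $\mathbb{F}^k$. For a polynomial $f$ of degree at most two in
$k$ variables over $\mathbb{F}$, put
\[
 \chi_x(f)=(-1)^{\Tr f(x)},\qquad\psi_f=d^{-1/2}\sum_x\chi_x(f)\ket x\;.
\]
The problem is to distinguish the pure states $\psi_f$ from the maximally mixed
state $\id/d$. The separable test below uses the parity checks of the quadratic
Reed--Muller code over $\mathbb{F}$, which is the basic example of a design
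locally correctable code in~\cite{km}.

A product $\chi_{x_1}\cdots\chi_{x_r}$ is a character of the additive group of
the polynomials $f$. It is trivial if and only if $\sum_i\mu(x_i)=0$ for every
monomial $\mu$ of degree at most two. The four points of an affine line satisfy
this condition, since $\sum_{\lambda\in\mathbb{F}}\lambda^e=0$ for $e=0,1,2$.

\begin{lemma}\label{lem:moments}
Let $v$ be a unit vector, let $q\ge1$ be an integer, and let $f$ be uniformly
random. Then $\EE_f\bigl(d\,|\langle v,\psi_f\rangle|^2\bigr)^q\le16^{q^2}$.
\end{lemma}

\begin{proof}
We expand the moment in terms of self-dual codes, as is done for stabilizer
states in~\cite{gnw}. It is at most the sum of $\prod_i|v_{x_i}|$ over all
tuples $(x_1,\dots,x_{2q})$ for which $\prod_i\chi_{x_i}$ is trivial. For such
a tuple, the rows of the matrix with columns $x_i$ span a subspace
$\mathcal{C}\subseteq\mathbb{F}^{2q}$ with
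$\mathcal{C}\subseteq\mathcal{C}^\perp$ for the standard bilinear form. If
$\dim\mathcal{C}<q$, then $\mathcal{C}^\perp$ contains a vector
$c\notin\mathcal{C}$ with $\sum_ic_i=0$. This vector satisfies
$c\cdot c=(\sum_ic_i)^2=0$, so it can be added to $\mathcal{C}$. Hence the rows
lie in a subspace with $\mathcal{C}=\mathcal{C}^\perp$. There are at most
$4^{2q^2}$ such subspaces.

Fix one of them, and let $J$ be a set of $q$ coordinates onto which it projects
bijectively. It also projects bijectively onto the complement of $J$, because a
vector of $\mathcal{C}^\perp$ that is supported on $J$ is zero. So the tuples
with all rows in $\mathcal{C}$ are parametrized both by $(x_i)_{i\in J}$ and by
$(x_i)_{i\notin J}$. By the Cauchy--Schwarz inequality they contribute at most
$1$ to the sum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limits}, part 1]
For every ordering $(x,x',y,y')$ of the points of an affine line and all signs
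$a,b$, take $1/8$ times the projection onto the unit vector
\[
 \half\,(\ket x+a\ket{x'})\otimes(\ket y+b\ket{y'})\;.
\]
Two distinct points lie on exactly one line. There are eight orderings of that
line with the first point in $\{x,x'\}$ and the second in $\{y,y'\}$. Hence
these operators, together with the projections $\proj x\otimes\proj x$, form a
separable measurement on two copies. We reject if the outcome has $ab=-1$ and
accept otherwise.

On $\psi_f$ we always have $ab=(\chi_x\chi_{x'}\chi_y\chi_{y'})(f)=1$. On
$\id/d$ the acceptance probability is $\frac1d+\half(1-\frac1d)\le\frac58$. So
three repetitions solve the problem.

Now consider a single-copy protocol with $N$ copies. Let $v_1,\dots,v_N$ be its
outcomes on $\id/d$, and let $f$ be uniform and independent of them. Put
$r_i(f)=d\,|\langle v_i,\psi_f\rangle|^2$ and $R_i=r_1\cdots r_i$, with
$R_0=1$. The distribution of the outcomes on a random state $\psi_f$ has
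density $\EE_fR_N$ with respect to their distribution on $\id/d$. By H\"older's
inequality and Lemma~\ref{lem:moments} with $q=2i$,
\begin{equation}\label{eq:holder}
 \EE_v\EE_fR_i^2\le16^{4i^2}\;.
\end{equation}
Fix the first $i$ outcomes and put $W=\EE_fR_i(f)(\psi_f\psi_f^*-\id/d)$. If
the next measurement is $M$, then the conditional expectation of
$|\EE_f(R_{i+1}-R_i)|$ is
\[
 \sum_t|\tr M_tW|\le\|W\|_1\le\sqrt d\,\|W\|_2\;.
\]
The diagonal of $W$ vanishes, and $W_{xy}=d^{-1}\EE_fR_i\chi_x\chi_y$ for
$x\ne y$. The character $\chi_x\chi_y$ determines $u=x+y\neq0$ through the
linear monomials. Through the quadratic monomials it determines the matrix
$xu^{\mathsf T}+ux^{\mathsf T}$, and therefore $x$ up to adding a multiple of
$u$. Thus each character arises from at most four ordered pairs, and Bessel's
inequality gives $\|W\|_2^2\le4d^{-2}\EE_fR_i^2$.

Summing over $i$ and using~\eqref{eq:holder}, we see that the total variation
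distance of the two outcome distributions is
\[
 \half\EE_v|\EE_fR_N-1|\le N\cdot16^{2N^2}/\sqrt d\;.
\]
A correct protocol makes this distance at least $1/3$. Hence
$N=\Omega(\sqrt{\log d})$.
\end{proof}

\subsection{A Search Problem}

Our second example is a two-sided version of the hidden matching problem of
Bar-Yossef, Jayram, and Kerenidis~\cite{bjk}. Let $D=2^k=\sqrt d$, and let all
indices range over $\mathbb{F}_2^k$. For a sign matrix $x=(x_{j,i})$, put
\[
 \phi_j=D^{-1/2}\sum_ix_{j,i}\ket i,\qquad
 \rho_x=\frac1D\sum_j\proj j\otimes\phi_j\phi_j^*\;.
\]
We call the content of the first register the label. The task is to output two
distinct labels $j,j'$, two indices $i,i'$, and the two signs
$x_{j,i}\,x_{j,i+u}$ and $x_{j',i'}\,x_{j',i'+u}$, where $u=j+j'$. The answer
has to be correct with probability at least $2/3$ for every $x$.

\begin{proof}[Proof of Theorem~\ref{thm:limits}, part 2]
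Two players first measure and exchange their labels, which differ with
probability $1-1/D\ge3/4$. Each of them then measures the second register in
the basis $(\ket i\pm\ket{i+u})/\sqrt2$. This yields an index together with the
required sign.

For the lower bound let $x$ be uniformly random. Since $\rho_x$ is block
diagonal, we may assume that in step $t$ the protocol first reads a label $j_t$
and then measures the second register, with outcome $v_t$. The label $j_t$ is
uniform and independent of all earlier outcomes. For a protocol with $N$ copies
let $\beta=\binom N2/D$ and
\[
 Z=\sum_{t<t'}\sum_i|v_{t,i}|^2\,|v_{t,\,i+j_t+j_{t'}}|^2\;.
\]
Averaging each term over $j_{t'}$ shows that $\EE Z=\beta$. The probability
that a label occurs twice is at most $\beta$.

Condition on a sequence of outcomes with distinct labels. The rows of $x$ are
then independent. Row $j_t$ has density $|\sum_i\bar v_{t,i}x_{j_t,i}|^2$ with
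respect to the uniform distribution, and the rows of labels that were not seen
are uniform. An answer that uses an unseen label is therefore correct with
probability at most $1/2$. Otherwise the answer uses labels $j_t$ and $j_{t'}$
with $t<t'$. The conditional mean of $x_{j_t,i}\,x_{j_t,i+u}$ has absolute
value at most $2|v_{t,i}||v_{t,i+u}|\le2\sqrt Z$. So the answer is correct with
probability at most $\half+\sqrt Z$.

Altogether, the success probability is at most $\half+\beta+\sqrt\beta$. It can
reach $2/3$ only if $N=\Omega(\sqrt D)=\Omega(d^{1/4})$.
\end{proof}

This example also shows that the dependence on $m$ in Theorem~\ref{thm:main-2}
cannot be dropped. For each $x$, consider the event that the answer of the LOCC
protocol is correct for $x$. Given estimates of all these probabilities, we
could find a distribution on answers that fits them best, and a sample from it
would solve the search problem.

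\begin{thebibliography}{99}

\bibitem{acq}
D.~Aharonov, J.~Cotler, and X.-L. Qi.
Quantum algorithmic measurement.
\emph{Nature Communications}, 13:887, 2022.

\bibitem{ab}
O.~Akresh and J.~Beckey.
Tight bounds for purity and product testing from partial transposition.
arXiv:2608.27217, 2026.

\bibitem{abl}
O.~Akresh, J.~Beckey, and F.~Leditzky.
Tight universal bounds on quantum data hiding with multipartite Werner states.
arXiv:2609.40332, 2026.

\bibitem{ahs}
S.~Arunachalam, V.~Havlicek, and L.~Schatzki.
On the role of entanglement and statistics in learning.
arXiv:2306.03161, 2023.

\bibitem{bjk}
Z.~Bar-Yossef, T.~S. Jayram, and I.~Kerenidis.
Exponential separation of quantum and classical one-way communication
complexity.
In \emph{Proc. of 36th STOC}, 2004.

\bibitem{bjks}
Z.~Bar-Yossef, T.~S. Jayram, R.~Kumar, and D.~Sivakumar.
An information statistics approach to data stream and communication complexity.
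\emph{J. Comput. Syst. Sci.}, 68(4):702--732, 2004.

\bibitem{beckey}
J.~Beckey, L.~Coffman, A.~Shlosberg, L.~Schatzki, and F.~Leditzky.
Product testing with single-copy measurements.
arXiv:2510.07820, 2025.

\bibitem{bennett}
C.~H. Bennett, D.~P. DiVincenzo, C.~A. Fuchs, T.~Mor, E.~Rains, P.~W. Shor,
J.~A. Smolin, and W.~K. Wootters.
Quantum nonlocality without entanglement.
\emph{Phys. Rev. A}, 59:1070--1091, 1999.

\bibitem{bh}
F.~G. S.~L. Brand\~ao and A.~W. Harrow.
Quantum de Finetti theorems under local measurements with applications.
In \emph{Proc. of 45th STOC}, 2013.

\bibitem{bgmnw}
M.~Braverman, A.~Garg, T.~Ma, H.~L. Nguyen, and D.~P. Woodruff.
Communication lower bounds for statistical estimation problems via a
distributed data processing inequality.
In \emph{Proc. of 48th STOC}, 2016.

\bibitem{bcl}
S.~Bubeck, S.~Chen, and J.~Li.
Entanglement is necessary for optimal quantum property testing.
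In \emph{Proc. of 61st FOCS}, 2020.

\bibitem{cchl}
S.~Chen, J.~Cotler, H.-Y. Huang, and J.~Li.
Exponential separations between learning with and without quantum memory.
In \emph{Proc. of 62nd FOCS}, 2021. arXiv:2111.05881.

\bibitem{locc}
E.~Chitambar, D.~Leung, L.~Man\v{c}inska, M.~Ozols, and A.~Winter.
Everything you always wanted to know about LOCC (but were afraid to ask).
\emph{Commun. Math. Phys.}, 328:303--326, 2014.

\bibitem{gronemeier}
A.~Gronemeier.
Asymptotically optimal lower bounds on the NIH-multi-party information
complexity of the AND-function and disjointness.
In \emph{Proc. of 26th STACS}, pages 505--516, 2009.

\bibitem{gnw}
D.~Gross, S.~Nezami, and M.~Walter.
Schur--Weyl duality for the Clifford group with applications.
\emph{Commun. Math. Phys.}, 385:1325--1393, 2021.

\bibitem{harrow}
A.~W. Harrow.
Approximate orthogonality of permutation operators, with application to quantum
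information.
arXiv:2309.00715, 2023.

\bibitem{hw}
P.~Hausladen and W.~K. Wootters.
A `pretty good' measurement for distinguishing quantum states.
\emph{J. Modern Optics}, 41:2385--2390, 1994.

\bibitem{hh}
M.~Hinsche and J.~Helsen.
Single-copy stabilizer testing.
arXiv:2410.07986, 2024.

\bibitem{jayram}
T.~S. Jayram.
Hellinger strikes back: A note on the multi-party information complexity of
AND.
In \emph{Proc. of APPROX-RANDOM}, 2009.

\bibitem{jmnr}
M.~Joseph, J.~Mao, S.~Neel, and A.~Roth.
The role of interactivity in local differential privacy.
arXiv:1904.03564, 2019.

\bibitem{jmr}
M.~Joseph, J.~Mao, and A.~Roth.
Exponential separations in local differential privacy.
arXiv:1907.00813, 2019.

\bibitem{junge}
M.~Junge, R.~Renner, D.~Sutter, M.~M. Wilde, and A.~Winter.
Universal recovery maps and approximate sufficiency of quantum relative
entropy.
\emph{Ann. Henri Poincar\'e}, 19:2955--2978, 2018.

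\bibitem{km}
P.~K. Kothari and P.~Manohar.
Exponential lower bounds for smooth 3-LCCs and sharp bounds for designs.
In \emph{Proc. of 65th FOCS}, 2024.

\bibitem{ls}
K.~Li and G.~Smith.
Quantum de Finetti theorem under fully-one-way adaptive measurements.
\emph{Phys. Rev. Lett.}, 114:160503, 2015.

\bibitem{noller}
J.~N\"oller, V.~T. Tran, M.~Gachechiladze, and R.~Kueng.
An infinite hierarchy of multi-copy quantum learning tasks.
arXiv:2510.08070, 2025.

\bibitem{wilde-rec}
M.~M. Wilde.
Recoverability in quantum information theory.
\emph{Proc. R. Soc. A}, 471:20150338, 2015.

\bibitem{wilde-book}
M.~M. Wilde.
\emph{Quantum Information Theory}.
Cambridge University Press, second edition, 2017.

\bibitem{full-locc}
A quantum de Finetti theorem for full LOCC.
Preprint, arXiv:2612.22902, 2026.

\bibitem{unent}
On the power of unentanglement with LOCC measurements.
Preprint, arXiv:2612.27178, 2026.

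\end{thebibliography}

\end{document}
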